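# The holomorphic anomaly equation for Kodaira–Spencer gravity on compact Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bershadsky, Cecotti, Ooguri and Vafa predicted that the $g$-loop Feynman integrals $F_g$ of Kodaira–Spencer gravity on a compact Calabi–Yau threefold are independent of the Kähler class and satisfy the holomorphic anomaly equation. Wang and Yan defined these integrals rigorously. We prove the prediction in every genus. We also prove that the integrals grow at most polynomially in algebraic degenerations, so that the holomorphic ambiguity is a rational function. The key step is a cancellation of local anomalies in families, to all loop orders, which we reduce to the invariant theory of three vectors in $\mathbb C^3$.

## 1. Introduction

### 1.1 The amplitudes

Let $X$ be a compact connected Kähler threefold with a holomorphic volume form $\Omega$ and a Ricci-flat Kähler metric. The graded commutative algebra $PV(X)=\Omega^{0,*}(X,\wedge^*T_X)$ acts on differential forms, vectors by contraction and $(0,1)$-forms by left multiplication. We transport $\partial,\bar\partial,\bar\partial^*$ and $\Delta=[\bar\partial,\bar\partial^*]$ to $PV(X)$ by the isomorphism $\alpha\mapsto\alpha\Omega$. Put $\operatorname{Tr}\alpha=\int_X\alpha\Omega\wedge\Omega$, and let $P_t$ be the kernel of $\partial\bar\partial^*e^{-t\Delta}$ with respect to $\operatorname{Tr}$.

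Let $\Gamma$ be a connected trivalent graph with vertex set $V$, edge set $E$ and $n$ labelled legs. Loops and multiple edges are allowed. Put $P_{t_e}$ on each edge $e$ and a harmonic $\alpha_i\in PV(X)$ on the $i$-th leg, multiply, and apply $\operatorname{Tr}$ at every vertex. For $2g-2+n>0$ define
$$
F_{g,n}(\alpha_1,\dots,\alpha_n)=\sum_{b_1(\Gamma)=g}\frac1{|\operatorname{Aut}\Gamma|}\int_{(0,\infty)^E}\operatorname{Tr}_V\Big(\prod_eP_{t_e}\prod_i\alpha_i\Big)\,dt,\qquad F_g=F_{g,0}. \tag{1}
$$
These numbers do not change when the metric is rescaled. They are multiplied by $c^{2-2g}$ when $\Omega$ is multiplied by $c$.

### 1.2 Previous results

Bershadsky, Cecotti, Ooguri and Vafa [BCOV] proposed that (1) is the genus $g$ B-model, and derived the holomorphic anomaly equation by a worldsheet argument. The main mathematical results so far are these.

* The genus one invariant is defined by analytic torsion, and its anomaly equation is known; see Fang–Lu–Yoshikawa [FLY].
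* Costello and Li formulated the quantization problem. They solved it on elliptic curves [CL1, Li] and, by coupling to open strings, on flat space [CL2].
* Wang and Yan [WY1] defined $F_g$ by Cauchy principal values. They conjectured that it is independent of the Kähler class and is mirror to Gromov–Witten theory. Extending [W], they proved in [WY2, Theorem 1.1] that heat kernel regularization converges and gives the same value. So (1) is their invariant, up to a sign $(\pm1)^{g-1}$ that depends on conventions.
* Li and Wang [LW] have announced a solution of the quantum master equation on any fixed compact Calabi–Yau manifold, together with independence of the Ricci-flat metric. Their construction uses integrals over moduli spaces of curves, and detailed proofs are deferred to a later paper. They do not vary the complex structure.
* Shen and Tu [ST] proved the holomorphic anomaly equation for categorical enumerative invariants. These are defined algebraically, and no comparison with (1) is known.

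### 1.3 Results

**Theorem A.** *For $g\ge2$, the number $F_g$ depends only on $(X,\Omega)$ and not on the Kähler class.*

Suppose now that $h^{1,0}(X)=0$, so that also $h^{2,0}(X)=0$. Let $M$ be the Kuranishi space, which is smooth, and let $\Omega$ vary holomorphically over it. Let $\mu_i$ be the harmonic Kodaira–Spencer form of a coordinate field $\partial_i$ on $M$. Put
$$
e^{-K}=\Big|\int\Omega\wedge\bar\Omega\Big|,\quad G_{i\bar j}=\partial_i\partial_{\bar j}K,\quad C_{ijk}=\operatorname{Tr}(\mu_i\mu_j\mu_k),\quad \bar C_{\bar i}^{jk}=e^{2K}G^{j\bar a}G^{k\bar b}\,\overline{C_{iab}} .
$$
Regard $F_{g,n}(\mu_{i_1},\dots,\mu_{i_n})$ as a tensor on $M$. On it, let $\nabla_i$ be the Levi-Civita derivative of $G$ plus $(2-2g)\partial_iK$. Let $\zeta_{p,q}$ be the spectral zeta function on $(p,q)$-forms for the Ricci-flat metrics in a constant Kähler class, and put
$$
F_1=\tfrac12\sum_{p,q}(-1)^{p+q}pq\,\zeta_{p,q}'(0).
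$$
Up to an additive constant this is $-\frac12\log\tau_{\rm BCOV}$ in the notation of [FLY].

**Theorem B (holomorphic anomaly equation).** *The amplitudes* (1) *are smooth on $M$ and satisfy*
$$
F_{0,3}=C,\qquad F_{1,1}=\partial F_1,\qquad F_{g,n+1}=\nabla F_{g,n}. \tag{2}
$$
*For every $g\ge2$,*
$$
\partial_{\bar i}F_g=\frac12\,\bar C_{\bar i}^{jk}\Big(\nabla_j\nabla_kF_{g-1}+\sum_{r=1}^{g-1}\nabla_jF_r\,\nabla_kF_{g-r}\Big). \tag{3}
$$

Equation (3) is integrated in [BCOV, §6] by an algebraic manipulation. Choose *propagators* $S^{jk}=S^{kj}$, $S^j$, $S$ with
$$
\partial_{\bar i}S^{jk}=\bar C^{jk}_{\bar i},\qquad \partial_{\bar i}S^j=G_{k\bar i}S^{jk},\qquad \partial_{\bar i}S=G_{j\bar i}S^j. \tag{4}
$$
Then (2), (3) and the genus one equation of [FLY] imply that $F_g=\mathcal G_g+f_g$. Here $\mathcal G_g$ is an explicit sum of contractions of the propagators with the $F_{h,n}$, $h<g$, with coefficients polynomial in $\chi(X)$. The function $f_g$ is holomorphic and is called the *holomorphic ambiguity*. Computations in physics assume that it is rational.

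Let $\mathcal H$ be the bundle with fibres $H^3(X,\mathbb C)$. Any holomorphic Lagrangian complement of the Hodge subbundle $\mathrm{Fil}^2\subset\mathcal H$ gives a solution of (4); see §8. In an algebraic family, algebraic complements exist Zariski locally.

**Theorem C.** *Let $\mathcal X\to M$ be a smooth projective family of Calabi–Yau threefolds with $h^{1,0}=0$ over a smooth algebraic variety, with an algebraic relative volume form $\Omega$.*

1. *Let $s$ be a local parameter at a point at infinity of an algebraic curve in $M$. For each $(g,n)$ there is $N$ such that, for small $s$,*
$$|F_{g,n}(\mu_1,\dots,\mu_n)|\le|s|^{-N}\prod_i\|\mu_i\|$$
*for all harmonic $\mu_i\in\Omega^{0,1}(X_s,T)$, where $\|\cdot\|$ is the Weil–Petersson norm.*
2. *Suppose that the Kodaira–Spencer map is an isomorphism, and that the propagators come from an algebraic Lagrangian complement of $\mathrm{Fil}^2$. Then every $f_g$ is a regular algebraic function on $M$.*

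Theorem A is part (1) of the conjecture in [WY1]. Its statement is contained in the announcement [LW]; the proof here uses neither that note nor moduli of curves. To my knowledge Theorems B and C are new. I do not prove part (2) of the conjecture, the comparison with Gromov–Witten invariants, and I do not determine the orders of the poles of $f_g$.

### 1.4 Method

Stokes' theorem in the variables $t_e$ expresses $\bar\partial F_g$ as a term at $t_e=\infty$ plus one term for each collapsing subgraph. The first term is the right side of (3). Each of the others reduces to flat graphs with exactly four legs, some of which carry curvature.

Four momenta in $\mathbb C^3$ with sum zero have only one $SL_3$-invariant, a determinant. Together with symmetry in the four legs, this forces the anomaly to be proportional to the divergence of the inputs, which vanishes. A lemma on products of linear ideals makes the cancellation global.

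Sections 3 and 4 adapt to families the use of Getzler's rescaling in [WY1] and of compactified Schwinger parameters in [W, WY2]. We give full proofs because we need the components along the base and the exact leading term. The treatment of curvature as a formal vector field goes back to Kapranov [Ka] and also appears in [LW].

## 2. Propagators in families

In §§2–6, $\mathcal X\to B$ is a family of compact Kähler threefolds over a disc with coordinate $s$. It carries a holomorphic relative volume form $\Omega$ and a smooth family of Ricci-flat metrics, whose Kähler classes may vary. All commutators are graded. Put
$$
R=\Omega^{0,*}(B),\qquad \mathcal E=\Omega^{0,*}(\mathcal X,\wedge^*T_{\mathcal X/B}).
$$
Let $\mathcal E_V$, or $\mathcal E_n$, be the analogous algebra on the fibre product of $V$, or $n$, copies of $\mathcal X$. The map $\alpha\mapsto\alpha\Omega$ identifies $\mathcal E$ with the forms on $\mathcal X$ modulo $ds$, and $\partial+\bar\partial$ with $d$. Fibre integration gives an even $R$-linear map $\operatorname{Tr}:\mathcal E\to R$ that commutes with $\bar\partial$.

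### 2.1 Local formulas

By a *chart* we mean holomorphic coordinates $(x^1,x^2,x^3,s)$ with $\Omega=dx^1dx^2dx^3$, together with a smooth function $\varphi$ such that $\varphi_{i\bar j}$ is the metric on the fibres. By Ricci-flatness, $\det\varphi_{i\bar j}$ is a function of $s$ alone. We rescale the metrics so that it equals $1$. Put
$$
u_j=\partial\varphi/\partial\bar x^j,\qquad D^j=\varphi^{i\bar j}\,\partial/\partial x^i .
$$
The forms $du,d\bar x,ds,d\bar s$ are a complex coframe, and the dual vector fields commute. Those dual to $du_j$ are the $D^j$. Write $\bar D_j$ for those dual to $d\bar x^j$.

Let $\theta^j$ be $D^j$ regarded as an odd element of $\mathcal E$. Locally $\mathcal E=C^\infty[\theta,d\bar x,d\bar s]$. We let $D^j$ and $\bar D_j$ act on the coefficients, and put $\iota_j=\partial/\partial(d\bar x^j)$.

On a fibre, $\Omega$ is parallel, and $\theta^j,d\bar x^j$ are parallel in the $(1,0)$ directions. So $D^j$ acts as a covariant derivative and is divergence free, and
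$$
\partial=D^j\,\partial/\partial\theta^j .
$$
Define $b=-D^j\iota_j$.

A change of chart transforms $u$ by an affine map with linear part in $SL_3$, whose coefficients are antiholomorphic along the fibres. The transition matrices of $\theta$ and of $(d\bar x,d\bar s)$ are also antiholomorphic along the fibres. Hence $b$ is a global $R$-linear operator. It satisfies $b^2=[b,\partial]=0$, and it equals $\bar\partial^*$ modulo $d\bar s$.

In a chart, define the even element
$$
A=-(\bar\partial u_k)\,\theta^k .
$$
Then
$$
\partial A=D^k\bar\partial u_k=\bar\partial\log\det\varphi_{i\bar j}=0. \tag{5}
$$
So $[\partial,A]$ is a derivation. It agrees with $\bar\partial$ on $u_k$ and $\theta^k$, and it kills $\bar x,s,\bar s,d\bar x,d\bar s$. Therefore
$$
\Delta:=[\bar\partial,b]=-D^j\bar D_j+[[\partial,A],b]. \tag{6}
$$
A change of chart adds to $A$ a vector field that is affine in $u$. Thus *the derivatives $D^\alpha A$ with $|\alpha|\ge2$ are the components of global tensors.*

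The operator $\Delta$ is $R$-linear and commutes with $\partial$, $b$ and $\bar\partial$. It differentiates only along the fibres, with scalar principal part $-\varphi^{i\bar j}\partial_i\partial_{\bar j}$. So it is a smooth family of generalized Laplacians. It has a heat kernel that is smooth in $s$ and has the usual small-time expansion [BGV, Chapter 2].

### 2.2 Kernels

An element $k\in\mathcal E_2$ acts by $\alpha\mapsto\operatorname{Tr}_2\big(k(1,2)\alpha(2)\big)$. We use the same letter for an operator and its kernel, and put
$$
H_t=e^{-t\Delta},\qquad Q_t=\partial e^{-t\Delta},\qquad P_t=\partial b\,e^{-t\Delta}.
$$
The kernel $\delta$ of the identity is even and symmetric. By the local formulas, $\partial_1\delta=\partial_2\delta$, $b_1\delta=b_2\delta$ and $\bar\partial\delta=0$. It follows that $P_t$ is even, $Q_t$ is odd, both are symmetric, and
$$
\partial_1P_t=\partial_2P_t=0,\qquad \bar\partial P_t=\frac{d}{dt}Q_t. \tag{7}
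$$

Let $\kappa:H^{p,q}(X_s)\to H^{p+1,q-1}(X_s)$ be the component of that type of the Gauss–Manin derivative $\nabla^{GM}_{\bar s}$. Extend it by zero on the orthogonal complement of the harmonic forms.

**Lemma 2.1.** *As $t\to\infty$, we have $P_t\to0$ and $Q_t\to d\bar s\,\kappa$. The convergence is exponential in every $C^N$ norm and locally uniform in $s$.*

*Proof.* The operator $\Delta$ is block triangular with respect to $d\bar s$, with the ordinary Laplacian on the diagonal. Let $\Pi$ be the spectral projection onto its generalized kernel. The Hodge numbers are constant, so $\Pi$ is smooth in $s$ and $H_t(1-\Pi)$ decays exponentially.

Modulo $d\bar s$, $\Pi$ is the harmonic projection. Hence $\partial\Pi$, $b\Pi$ and $\Delta\Pi$ are divisible by $d\bar s$, and the product of any two of them vanishes. So $P_t\Pi=0$ and $Q_t\Pi=\partial\Pi=d\bar s\,\kappa'$, where $\kappa'$ is an operator on harmonic forms.

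Lift a smooth family $\alpha$ of harmonic $(p,q)$-forms to $\tilde\alpha\in\operatorname{im}\Pi$. Modulo $ds$ we have $d\tilde\alpha=d\bar s\wedge(\kappa'\alpha+\beta)$, with $\beta$ of type $(p,q)$. Cartan's formula gives $\nabla^{GM}_{\bar s}[\alpha]=[\kappa'\alpha+\beta]$. Hence $\kappa'=\kappa$. ∎

## 3. The heat kernel near the diagonal

### 3.1 The flat model

On $\mathbb C^3$ use coordinates $z_j$ and $v^j=\bar z_j$, and take $\varphi=z\cdot v$. Then $D=\partial_z$, $\bar D=\partial_v$ and $A=0$. We write the flat kernels as $\mathsf H,\mathsf Q,\mathsf P$. Thus
$$
\mathsf H_t=c\,t^{-3}e^{-(z-z')\cdot(v-v')/t}\prod_j(dv^j-dv'^j)\prod_j(\theta^j-\theta'^j). \tag{8}
$$

A *background* is an expression $\mathsf A=\mathsf A_k(z)\theta^k$, where the $\mathsf A_k$ are polynomials with odd coefficients in a finite Grassmann algebra $\Lambda$. Put
$$
U=[[\partial,\mathsf A],b],\qquad \Delta^{\mathsf A}=-\partial_z\cdot\partial_v+U,
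$$
and define $\mathsf H^{\mathsf A},\mathsf Q^{\mathsf A},\mathsf P^{\mathsf A}$ from $\Delta^{\mathsf A}$ as before. The Duhamel series in $U$ terminates. Conjugating $U$ by the flat heat semigroup replaces $z$ by $z+t\partial_v$. So $\mathsf H^{\mathsf A}_t$ is $t^{-3}$ times the Gaussian in (8) times a polynomial.

**Lemma 3.1.**

(a) *We have*
$$
\mathsf P^{\mathsf A}_t=\sum_{k\ge0}\int_{t_0+\dots+t_k=t}\mathsf P_{t_0}\,\mathsf A\,\mathsf P_{t_1}\cdots\mathsf A\,\mathsf P_{t_k}.
$$
*The operator $\mathsf Q_t^{\mathsf A}$ is given by the same formula, summed over the $k+1$ ways of replacing one $\mathsf P$ by $\mathsf Q$.*

(b) *Let $\mathcal V=(v-v')^j\iota_j$ act on the first variable. Then $(\mathcal V-tb)\mathsf H^{\mathsf A}_t=0$.*

(c) *Adding an affine background $(c_k+\Theta_k^jz_j)\theta^k$ to $\mathsf A$ changes $\mathsf P^{\mathsf A}$ and $\mathsf Q^{\mathsf A}$ by the substitution $dv^j\mapsto dv^j-\Theta^j_kv^k$ in both variables.*

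*Proof.* (a) Direct expansion gives
$$
\partial b\,U=-\partial b\,\mathsf A\,\partial b,\qquad \partial\, U=-\partial\,\mathsf A\,\partial b-\partial b\,\mathsf A\,\partial .
$$
Apply these repeatedly in the Duhamel series, using that $\partial$ and $b$ commute with the flat heat operator.

(b) The operator $\mathcal V$ commutes with $\partial$, $b$ and $\mathsf A$, so $[\Delta^{\mathsf A},\mathcal V]=b$. Hence $(\mathcal V-tb)e^{-t\Delta^{\mathsf A}}=e^{-t\Delta^{\mathsf A}}\mathcal V$. Apply this to $\delta$, which $\mathcal V$ kills.

(c) The affine term adds $-\Theta_k^j\iota_jD^k$ to $\Delta^{\mathsf A}$. Let $\mathcal N=\Theta^j_kv^k\iota_j$. It commutes with $\partial$, $b$ and $\mathsf A$, and the new operator equals $e^{-\mathcal N}\Delta^{\mathsf A}e^{\mathcal N}$. The automorphism $e^{-\mathcal N}$ is the stated substitution, and it preserves $\operatorname{Tr}$. ∎

### 3.2 Comparison with the model

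Fix a point $x'$ in a chart. Put $z=u(x)-u(x')$, $v=\bar x-\bar x'$ and $dv=d\bar x-d\bar x'$. The Taylor series of a kernel at $x=x'$ lies in $\Lambda[[z,v]][dv,\theta,\theta']$, where $\Lambda$ is generated by $d\bar x'$ and $d\bar s$. On these series $D=\partial_z$ and $\bar D=\partial_v$.

Give $v,dv,t,dt$ *weight* one, and all other variables weight zero. Let $\mathcal J=(v,dv)$ and $\mathfrak m=(z,v)$. The weight zero part of $A$ is
$$
\mathsf A=\sum_\alpha \frac{z^\alpha}{\alpha!}\,(D^\alpha A_k)(x')\,\theta^k,\qquad A_k=-\bar\partial u_k .
$$
By the transport equations below, each Taylor coefficient of a model kernel involves only a finite jet of $\mathsf A$. So we may use this formal background. By (6), $\Delta^{\mathsf A}$ has weight $-1$ and $\Delta-\Delta^{\mathsf A}$ has weight $\ge0$.

Let $\sigma$ be the squared distance, normalized so that $\sigma=\varphi_{i\bar j}\zeta^i\bar\zeta^j+O(|\zeta|^3)$ with $\zeta=x-x'$.

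**Proposition 3.2.**

(a) *We have $\sigma\equiv z\cdot v$ modulo $\mathcal J^2$. The small-time expansions of $e^{\sigma/t}Q_t$ and $e^{\sigma/t}tP_t$ have weight $\ge0$. Their weight zero parts are $e^{z\cdot v/t}\mathsf Q_t^{\mathsf A}$ and $e^{z\cdot v/t}t\mathsf P^{\mathsf A}_t$.*

(b) *For every $N$ and $\varepsilon>0$ we can write*
$$Q_t+dt\,P_t=e^{-\sigma/t}q+\rho,$$
*where $\rho=O(t^N)$ in $C^N$ and $q$ is supported within distance $\varepsilon$ of the diagonal. In each chart, $q$ is a polynomial in $t$, $dt$, $y=v/t$ and $dy$ with $C^N$ coefficients. Its degree in $y$ is bounded independently of $N$.*

*Proof.* **The distance.** The eikonal equation is $\sigma=D^j\sigma\cdot\partial\sigma/\partial\bar x^j$. Every series congruent to $z\cdot v$ modulo $\mathcal J^2$ solves it modulo $\mathcal J^2$. Also $\sigma\equiv z\cdot v$ modulo $\mathcal J^2+\mathfrak m^3$.

Suppose that $\sigma\equiv z\cdot v+e$ modulo $\mathcal J^2$, with $e\in\mathfrak m^n$ and $n\ge3$. The linearization of the right side of the equation at $\sigma$ is the radial vector field. So $(n-1)e\in\mathcal J^2+\mathfrak m^{n+1}$. Induction on $n$ gives $\sigma\equiv z\cdot v$ modulo $\mathcal J^2$.

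**The heat kernel.** Write $H_t\sim e^{-\sigma/t}a$ and $\mathsf H^{\mathsf A}_t=e^{-z\cdot v/t}\mathsf a$, where $a$ and $\mathsf a$ are $t^{-3}$ times power series in $t$. By the eikonal equation,
$$
e^{\sigma/t}(\partial_t+\Delta)e^{-\sigma/t}=\partial_t+\Delta+t^{-1}\mathcal T,\qquad \mathcal T=-[\Delta,\sigma].
$$
This operator kills $a$, and the resulting recursion consists of the usual transport equations. The operator $\mathcal T$ preserves the powers of $\mathcal J$, and $\mathcal T-3$ acts on $\mathfrak m^n/\mathfrak m^{n+1}$ as multiplication by $n$.

The corresponding model operator is homogeneous of weight $-1$ and kills $\mathsf a$, so $\mathsf a$ has weight zero. The two operators differ by terms of weight $\ge0$. Writing $a-\mathsf a=\sum_{k\ge0}t^{k-3}f_k$, we get
$$
(\mathcal T-3+k)f_k+\Delta f_{k-1}\in\mathcal J^{4-k},\qquad f_0\in\mathfrak m,\qquad f_{-1}=0.
$$
Here nonpositive powers of $\mathcal J$ mean the whole ring.

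We claim that $f_k\in\mathcal J^{4-k}$. By induction on $k$, $(\mathcal T-3+k)f_k\in\mathcal J^{4-k}$. If $f_k\in\mathcal J^{4-k}+\mathfrak m^n$ and $n+k>0$, it follows that $f_k\in\mathcal J^{4-k}+\mathfrak m^{n+1}$. Induction on $n$ proves the claim. Thus $a-\mathsf a$ has weight $\ge1$.

After conjugation by $e^{\sigma/t}$, the operators $\partial$, $tb$ and $\mathcal V$ have weight $\ge0$, with the same weight zero parts as in the model. This proves (a). By Lemma 3.1(b), it also shows that $e^{\sigma/t}(\mathcal V-tb)H_t$ has weight $\ge1$.

**Proof of (b).** We have $Q_t+dt\,P_t=\partial(1-dt\,b)H_t$ and
$$
(1-dt\,b)H_t=\Big(1-\frac{dt}t\mathcal V\Big)H_t+\frac{dt}t(\mathcal V-tb)H_t .
$$
The operator $1-\frac{dt}t\mathcal V$ is the substitution $dv\mapsto t\,dy$. It turns terms of weight $\ge0$ into polynomials in $t,y,dy$. In the second summand we may replace $dv$ by $t\,dy$ because of the factor $dt$, and the extra unit of weight cancels $1/t$. Applying $\partial$ preserves this form, because $D\sigma\in\mathcal J$.

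To pass from Taylor series to functions, use $1=\sum_j v^j\bar v^j/|v|^2$. It shows that a function vanishing to sufficiently high order on the diagonal lies in any prescribed power of $(v)$, with $C^N$ coefficients. Finally, truncate the heat expansion at high order and cut it off near the diagonal. The terms of $a$ with positive powers of $t$ acquire at most two factors of $y$, which gives the degree bound. ∎

## 4. Graph integrals

### 4.1 Convergence

Let $\gamma$ be any finite graph, with vertex set $V$ and $m$ edges, and let $\Phi\in\mathcal E_V$. Consider the $R$-valued differential form in $t=(t_e)$,
$$
W=\operatorname{Tr}_V\Big(\prod_e(Q_{t_e}+dt_eP_{t_e})\cdot\Phi\Big).
$$
A *Hepp sector* is a region $t_{e_1}\le\dots\le t_{e_m}\le L$. On it we use the coordinates $r_k=t_{e_k}/t_{e_{k+1}}$ for $k<m$, and $r_m=t_{e_m}$.

**Proposition 4.1.** *On each Hepp sector, the coefficients of $W$ in the coordinates $r_k$ extend continuously to $[0,1]^{m-1}\times[0,L]$. They are bounded by $C\|\Phi\|_{C^N}$ for some $N$, locally uniformly in $s$. The same holds if one vertex is held fixed instead of being integrated.*

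*Proof.* Decompose every edge by Proposition 3.2(b). Absorb the remainders $\rho$ into $\Phi$, which may now depend continuously on $r$ and $dr$. Absorb the loops as well, since $y=dy=0$ on the diagonal. For small $\varepsilon$, after a partition of unity, each component of the remaining graph lies in one chart.

Choose a spanning forest $T$ greedily, in increasing order of $t_e$, and choose a root in each component. If a vertex is held fixed, make it a root. Let $\zeta_f$ be the difference of the coordinates of the ends of an edge $f$. The roots and the $\zeta_e$, $e\in T$, form a coordinate system. We have
$$
\zeta_f=\sum_{e\in T}c_{fe}\zeta_e,\qquad y_f=\sum_{e\in T}c_{fe}\frac{t_e}{t_f}\,y_e,\qquad c_{fe}\in\{0,\pm1\}.
$$
By the choice of $T$, $c_{fe}\ne0$ only if $t_e/t_f$ is a monomial in the $r_k$.

Put $\phi=\sum_f\sigma_f/t_f$, and substitute $d\bar\zeta_e=d(t_ey_e)$. The integrand becomes $e^{-\phi}$ times a polynomial in $y_e,dy_e$ ($e\in T$) and $dr$. Its coefficients are continuous in $r$ and $C^N$ in space. Only terms containing all the $dy_e$ survive $\operatorname{Tr}_V$. So it suffices to treat integrals
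$$
\int e^{-\phi}\,y^\alpha h\ \prod_{e\in T}t_e^{-3}\,d^6\zeta_e \tag{9}
$$
with $h$ compactly supported and $|\alpha|$ bounded independently of $N$.

Since $\sigma\in\mathcal J$, we have $\partial\phi/\partial\zeta=\mathcal My$, where
$$
\mathcal M=\mathcal M^0\otimes(\varphi_{i\bar j})+O(\varepsilon),\qquad \mathcal M^0_{ee'}=\sum_fc_{fe}c_{fe'}\frac{t_{e'}}{t_f}.
$$
The entries of $\mathcal M^0$ are bounded. It is conjugate, by $\operatorname{diag}(\sqrt{t_e})$, to the identity plus a positive semidefinite matrix, so $\det\mathcal M^0\ge1$. Hence $\mathcal M$ is invertible on the closed sector when $\varepsilon$ is small.

Now $ye^{-\phi}=-\mathcal M^{-1}\partial_\zeta e^{-\phi}$ and $\partial_\zeta y=0$. Repeated integration by parts reduces (9) to the case $\alpha=0$.

In that case substitute $\zeta_e=\sqrt{t_e}\,\eta_e$. Then $\zeta_f/\sqrt{t_f}=\sum_ec_{fe}\sqrt{t_e/t_f}\,\eta_e$. So $\phi$ is continuous in $(r,\eta)$, and $\phi\ge c\sum_e|\eta_e|^2$ on the support of $h$. Dominated convergence finishes the proof. ∎

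Edges with $t_e\ge1$ can be included in $\Phi$ and controlled by Lemma 2.1. So the integrals (1) converge absolutely and are continuous in $s$.

### 4.2 Boundary terms

Let $w=\operatorname{Tr}_V(\prod_eP_{t_e}\cdot\Phi)$, and let $w_e$ be obtained from it by replacing $P_{t_e}$ with $Q_{t_e}$. The part of $W$ of degree $m$ in the $dt_e$ is $w\,d^mt$. The part of degree $m-1$ is, up to an overall sign, the flux form of the vector field $(w_e)$. Define
$$
\mathcal O_\gamma(\Phi)=\int\lim_{r\to0}\Big(r^{m-1}\sum_ew_e(r\tau)\Big)\,d\tau,
$$
where $d\tau=\delta(\sum_e\tau_e-1)\,d^m\tau$ on the positive simplex. This is the flux through the face on which all edges of $\gamma$ collapse. It exists by Proposition 4.1.

Let $\Gamma$ be a trivalent graph without legs, and take $\Phi=1$. By (7), $\bar\partial w=\sum_e\partial w_e/\partial t_e$. Apply Stokes' theorem in each Hepp sector, first on $r_k\ge\epsilon$ and then letting $\epsilon\to0$. The faces shared by two sectors cancel. On the face $r_k=0$ the edges $e_1,\dots,e_k$ collapse. We obtain, as distributions in $s$,
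$$
\bar\partial\int_{(0,L]^E}w=\sum_e\int_{(0,L]^{E\setminus e}}w_e\big|_{t_e=L}\;-\sum_{\emptyset\ne\gamma\subset E}\int_{(0,L]^{E\setminus\gamma}}\mathcal O_\gamma(\Phi_\gamma). \tag{10}
$$
Here $\Phi_\gamma$ is the product of the smooth kernels $P_{t_f}$, $f\notin\gamma$, integrated over the vertices not on $\gamma$.

**Lemma 4.2.** *If $\gamma$ has at least two components containing edges, then $\mathcal O_\gamma=0$.*

*Proof.* Split $\gamma$ into two disjoint graphs, with $m_1,m_2\ge1$ edges, and fix $\tau$. Apply Proposition 4.1 to the top degree parts of $W$ and of $dt_e\wedge W$ for each graph. It shows that the product of its kernels, with at most one $Q$, is $O(r^{1-m_i})$ as a distribution of finite order. Hence $r^{m-1}w_e(r\tau)=O(r)$. ∎

Now let $\gamma$ be connected and trivalent, with $n$ legs, at least one edge, and a chosen root vertex $o$. For $\Phi\in\mathcal E_n$, define $\mathcal O_\gamma(\Phi)$ by placing the $i$-th variable of $\Phi$ at the vertex of the $i$-th leg.

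In flat space, for $\alpha_i\in\mathbb C[z,\theta]$, put
$$
\mathsf O_{\gamma,o}(\alpha_1,\dots,\alpha_n)=\int d\tau\ \operatorname{Tr}_{V\setminus o}\Big(\sum_e\mathsf Q_{\tau_e}\prod_{f\ne e}\mathsf P_{\tau_f}\prod_i\alpha_i\Big). \tag{11}
$$
By (8), this commutes with translations in both $z$ and $\theta$. It is a multidifferential operator with constant coefficients. Its *symbol* is a polynomial in the vectors $p_i=\partial_z$ and the odd covectors $\psi_i=\partial_\theta$, acting on the $i$-th input. Replacing $\partial_z$ by $D$, we can apply it to sections of $\mathcal E$ in a chart.

**Lemma 4.3.** *The quantity $\mathcal O_\gamma(\Phi)$ is the trace of a global section of $\mathcal E$, which in every chart equals*
$$
\sum_{\gamma'}\mathsf O_{\gamma',o}(A,\dots,A,\Phi).
$$
*Here $\gamma'$ runs over the graphs obtained by subdividing each edge of $\gamma$ some number of times and attaching a leg $A$ at each new vertex.*

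*Proof.* The global section is obtained by holding the root fixed in the definition of $\mathcal O_\gamma$. Fix $\tau$. The remainders $\rho$ do not contribute in the limit $r\to0$.

For a vertex $a\ne o$ put $v_a=\bar x_a-\bar x_o=rY_a$ and $dv_a=r\,dY_a$. Let $\mathcal J$ now be generated by all the $v_a$ and $dv_a$. By Proposition 3.2(a), the rooted version of $r^{m-1}w_e(r\tau)$ is a sum of terms $r^kI_r(Y^\alpha h)$. Here $k\ge0$ is the weight of the term, and
$$
I_r(Y^\alpha h)=r^{-3(|V|-1)}\int e^{-\phi}Y^\alpha h\prod_{a\neq o}d^6x_a .
$$
These integrals are bounded, by the proof of Proposition 4.1.

Let $\mathsf M$ be the graph Laplacian with conductances $1/\tau_e$, with the row and column of the root deleted. As $r\to0$:

1. $I_r(Y^\alpha h)\to0$ if $h\in\mathcal J$, because $v_a=rY_a$.
2. $I_r((\mathsf MY)_aY^\alpha h)-I_r(Y^\alpha D_ah)\to0$. Indeed, $\sigma\equiv z\cdot v$ gives $rD_a\phi\equiv(\mathsf Mv)_a$ modulo $\mathcal J^2$, and we can integrate the divergence-free field $D_a$ by parts.
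3. $I_r(h)\to\pi^{3(|V|-1)}(\det\mathsf M)^{-3}\,h|_{\rm diagonal}$, because $\det\varphi_{i\bar j}=1$.

These rules determine the limit from finitely many $D$-derivatives, on the diagonal, of the coefficients of the weight zero terms. The same rules hold exactly, for every $r$, for flat Gaussian integrals in which $h$ is a holomorphic polynomial. In particular, Proposition 4.1 applied in flat space shows that the $\tau$-integral in (11) converges absolutely.

The weight zero terms are given by Proposition 3.2(a). Modulo $\mathcal J$, the background based at $x_a$ is the translate by $u(x_a)-u(x_o)$ of the background $\mathsf A$ based at $x_o$. So the limit is the flat integral with kernels $\mathsf Q^{\mathsf A},\mathsf P^{\mathsf A}$, applied to the $D$-Taylor series of $\Phi$. Now expand by Lemma 3.1(a). ∎

## 5. Cancellation of the local anomalies

### 5.1 Flat space

For compactly supported inputs in flat space, $\operatorname{Tr}\mathsf O_{\gamma,o}=\mathcal O_\gamma$ does not depend on $o$. By integration by parts, this functional determines the symbol modulo $\sum_ip_i$ and $\sum_i\psi_i$. We call that class the *reduced symbol* of $\gamma$.

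**Lemma 5.1.** *Let $\gamma$ be as in* (11), *with first Betti number $h$.*

(a) *$\mathsf O_{\gamma,o}=0$ unless $n=4$. For $n=4$ its symbol is $SL_3$-invariant, linear in the $\psi_i$, and homogeneous of degree $6h+1$ in the $p_i$.*

(b) *If $h\ge1$ and some vertex carries two legs, then $\mathsf O_{\gamma,o}=0$.*

(c) *Consider a linear combination of graphs with four legs and Betti number $h$ that is invariant under relabelling the legs. Its reduced symbol is*
$$
c\,\det(p_1,p_2,p_3)^{2h}\sum_{i=1}^4p_i\cdot\psi_i \tag{12}
$$
*for some constant $c$.*

Note that $p_i\cdot\psi_i$ is the operator $\partial$ acting on the $i$-th input.

*Proof.* (a) Let $\gamma$ have $m$ edges and $l+1$ vertices. By (8), $\mathsf Q$ has degree $3$ in $dv$ and $\mathsf P$ has degree $2$. So (11) vanishes unless $2m+1=3l$. Since $n=3(l+1)-2m$, this means $n=4$. In that case $m=3h+1$ and $l=2h+1$.

Each kernel has degree $2$ in $\theta$. So the operator changes the $\theta$-degree by $2m-3l=-1$, which means that its symbol is linear in $\psi$.

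Apart from its Gaussian, each kernel is independent of $z$ and has degree $4$ in $(v,dv)$. After the $3l$ differentials are extracted, there remains a polynomial in $v$ of degree $4m-3l=6h+1$. Against the Gaussian it pairs only with Taylor terms of that degree in $z$.

Finally, all the data are invariant under $SU(3)$. So the symbol is invariant under $SL_3(\mathbb C)$.

(b) We may assume $n=4$. The vertex in question is joined to the rest of the graph by one edge. To reach top degree in $dv$, that edge must carry $\mathsf Q$. The rest of the graph has at least three vertices and carries only kernels $\mathsf P$.

By Lemma 3.1(b), $\mathsf P_t=t^{-1}\partial\mathcal V\mathsf H_t$. So each $\mathsf P$, and hence their product, is killed by contraction with the Euler field $\sum_av_a\cdot\partial_{v_a}$. A form of top degree in the relative positions with this property is zero.

(c) Eliminate $p_4$ and $\psi_4$. By (a) and the first fundamental theorem for $SL_3$, the reduced symbol has the form
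$$
\det(p_1,p_2,p_3)^{2h}\sum_{i,j\le3}c_{ij}\,p_i\cdot\psi_j .
$$
On $\sum_ip_i=0$ the determinant transforms by the sign character of $S_4$, so its even power is invariant. Hence the second factor is an invariant element of $\mathrm{Std}\otimes\mathrm{Std}$, where $\mathrm{Std}$ is the standard three-dimensional representation of $S_4$. By Schur's lemma the invariants form a line. That line is spanned by $\sum_{i=1}^4p_i\cdot\psi_i$. ∎

### 5.2 The global statement

Formula (12) shows that the anomaly is a total derivative in each chart. This is not enough, since Chern forms are also locally exact. We need a primitive that involves $A$ only through the tensors $D^\alpha A$, $|\alpha|\ge2$.

In the polynomial ring on $p_1,\dots,p_4\in\mathbb C^3$, let $I_i$ be the ideal generated by the components of $p_i$. Let $I_0$ be the ideal generated by the components of $\sum_ip_i$, and put $\mathfrak a=I_1^2I_2^2I_3^2I_4^2$.

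**Lemma 5.2.** *Every homogeneous $f\in I_0\cap\mathfrak a$ of degree at least $9$ lies in $I_0\mathfrak a$.*

*Proof.* Conca and Herzog [CH, Lemma 3.2] proved that, for ideals $J_1,\dots,J_d$ generated by linear forms,
$$
J_1\cdots J_d=\bigcap_{\emptyset\ne Z\subset\{1,\dots,d\}}\Big(\sum_{i\in Z}J_i\Big)^{|Z|}.
$$
Apply this to the nine factors of $I_0\mathfrak a$. There are three kinds of subset $Z$.

* If $Z$ omits $I_0$, the corresponding ideal contains $\mathfrak a$.
* Suppose that $Z$ contains $I_0$ and omits both copies of some $I_l$. The vectors $\sum_ip_i$ and $p_i$, $i\ne l$, form a coordinate system. So $f\in I_0\cap\prod_{i\ne l}I_i^2=I_0\prod_{i\ne l}I_i^2$, which lies in the corresponding ideal.
* Otherwise the corresponding ideal is a power, at most the ninth, of the maximal ideal. It contains $f$ by degree. ∎

Let $\mathcal O_{h,n}=\sum_\gamma\mathcal O_\gamma/|\operatorname{Aut}\gamma|$. The sum is over connected trivalent graphs with Betti number $h$, with $n$ labelled legs, and with at least one edge.

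**Theorem 5.3.** *If $\Phi\in\mathcal E_n$ satisfies $\partial_i\Phi=0$ for every $i$, then $\mathcal O_{h,n}(\Phi)=0$. This includes the case $n=0$.*

*Proof.* By Lemmas 4.3 and 5.1(a), we may assume $n\le4$, and only subdivisions with $k=4-n$ new vertices contribute.

**The case $n\ge1$.** Root every graph at the vertex of its last leg. Label the new legs $1,\dots,k$ and the old legs $k+1,\dots,4$.

If $h=0$, then $k=0$. If $h\ge1$, every four-legged graph whose legs lie on distinct vertices is a subdivision of a unique $\gamma$, obtained by deleting the first $k$ legs. The other four-legged graphs contribute zero by Lemma 5.1(b). By the orbit–stabilizer formula, the local density of $\mathcal O_{h,n}(\Phi)$ is therefore
$$
\frac1{k!}\sum_{\gamma'}\frac{\mathsf O_{\gamma',o}(A^{\otimes k}\otimes\Phi)}{|\operatorname{Aut}\gamma'|},
$$
where $\gamma'$ runs over all four-legged graphs with Betti number $h$.

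The root carries leg $4$, so the symbol of this sum does not involve $p_4$ or $\psi_4$. By (12) it is exactly
$$
c\,\det(p_1,p_2,p_3)^{2h}\Big(\sum_{i\le3}p_i\cdot\psi_i+(p_1+p_2+p_3)\cdot(\psi_1+\psi_2+\psi_3)\Big).
$$
The first three terms give zero, by (5) and the hypothesis on $\Phi$.

For the last term, apply $\det(p_1,p_2,p_3)^{2h}$ to $A^{\otimes k}\otimes\Phi$ and restrict the first three variables to their diagonal. Call the result $\Psi$. This operation is $SL_3$-invariant, and it differentiates every $A$ that occurs exactly $2h\ge2$ times. So $\Psi$ is a global element of $\mathcal E_2$, and $\partial_2\Psi=0$. Since $\partial$ is self-adjoint,
$$
\mathcal O_{h,n}(\Phi)=\frac c{k!}\operatorname{Tr}\big((\partial_1\Psi)|_{\rm diagonal}\big)=\frac c{k!}\operatorname{Tr}\big((\partial_2\Psi)|_{\rm diagonal}\big)=0 .
$$

**The case $n=0$.** Here $h\ge2$, and we show that each $\mathcal O_\gamma$ vanishes. Fix a root. Let $\mathsf s$ be the sum of $\mathsf O_{\gamma',o}$ over all subdivisions with four labelled new vertices. It is symmetric in its inputs, and the local density of $\mathcal O_\gamma$ is $\mathsf s(A,A,A,A)/24$.

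Restrict $\mathsf s$ to inputs that are vector fields. The output is then a multiple of $\theta^1\theta^2\theta^3$. The symbol is a polynomial $f(p_1,\dots,p_4)$ whose coefficients are four-linear forms in the vectors.

We claim that $f\in\mathfrak a$. For any background $\mathsf A$, the value $\mathsf s(\mathsf A,\mathsf A,\mathsf A,\mathsf A)/24$ is the flat integral of $\gamma$ with kernels $\mathsf Q^{\mathsf A},\mathsf P^{\mathsf A}$. Put the root at the origin. By Lemma 3.1(c), adding an affine background only translates the odd integration variables $dv_a$, so it does not change this integral. By polarization, $\mathsf s$ vanishes whenever one input is an affine vector field. This says that $f$ has order at least two in each $p_i$, which is the claim.

Let $d_l$ be the determinant of the three momenta other than $p_l$. Choose the signs so that all the $d_l$ agree modulo $I_0$. With $c$ as in (12), put
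$$
f_0=c\,d_1d_2d_3\,d_4^{\,2h-3}\sum_ip_i\cdot\psi_i .
$$
Then $f_0\in\mathfrak a$, and $f_0$ gives zero on $(A,A,A,A)$ by (5).

The operator $\sum_i\psi_i$ contributes nothing on four vector fields, because their product is zero. So (12) gives $f-f_0\in I_0\cap\mathfrak a$. Its degree is $6h+1\ge13$. By Lemma 5.2,
$$
f-f_0=\sum_j\Big(\sum_ip_i^j\Big)J_j,\qquad J_j\in\mathfrak a .
$$
Averaging over $SU(3)$, we may take $J$ to be $SL_3$-equivariant. Then $J_j(A,A,A,A)$ is built equivariantly from the tensors $D^\alpha A$, $|\alpha|\ge2$. So it defines a global vector field along the fibres, with values in $\mathcal E$. The density is $\frac1{24}D^jJ_j(A,A,A,A)$, a multiple of its divergence. Hence its trace is zero. ∎

## 6. The antiholomorphic derivative

Regard the kernel of $\kappa$ as a sum of tensor products of harmonic polyvector fields.

**Theorem 6.1.** *For every family as in §2 and every $g\ge2$, as distributions in $s$,*
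$$
\frac{\partial F_g}{\partial\bar s}=\frac12\Big(F_{g-1,2}+\sum_{r=1}^{g-1}F_{r,1}\otimes F_{g-r,1}\Big)(\kappa). \tag{13}
$$

*Proof.* For a trivalent graph without legs, $w$ has degree $4|E|-6|V|=0$ in $R$. So it is the function that appears in (1). Sum (10) over all such graphs of genus $g$, with weights $1/|\operatorname{Aut}\Gamma|$.

By Lemma 4.2, only connected $\gamma$ contribute to the last term. Cut $\Gamma$ at the $n$ half-edges that meet $\gamma$ but do not belong to it, and label them. This identifies pairs $(\Gamma,\gamma)$ with such a labelling with pairs consisting of an inner graph with $n$ legs and an outer graph. The identification respects automorphisms.

Fix the outer graph and its parameters $t_f$. They define a smooth $\Phi\in\mathcal E_n$, and $\partial_i\Phi=0$ by (7). The sum over the inner graphs is $\mathcal O_{h,n}(\Phi)$, which vanishes by Theorem 5.3. So the last term of (10) drops out of the sum for every $L$.

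Let $L\to\infty$. By Lemma 2.1 and Proposition 4.1, the marked edge in the remaining term comes to carry $d\bar s\,\kappa$. The other edges then matter only modulo $d\bar s$. Cutting the marked edge gives (13). The factor $\frac12$ accounts for its two orientations. ∎

**Proof of Theorem A.** Join two Kähler classes on $X$ by a segment. By Yau's theorem [Y] and the implicit function theorem, their Ricci-flat metrics are joined by a smooth path $\omega_a$.

Apply Theorem 6.1 to the product family $X\times B$ with metrics $\omega_{\operatorname{Re}s}$. The Hodge decomposition of $H^*(X)$ does not depend on the metric, so $\kappa=0$. Thus $F_g$ is holomorphic in $s$. It depends only on $\operatorname{Re}s$, so it is constant. ∎

## 7. The holomorphic derivative and the proof of Theorem B

Assume $h^{1,0}=0$, and shrink the Kuranishi space $M$ to a polydisc. Then $H^2(\mathcal X,\mathcal O)=0$, so a Kähler class on $X$ extends to a closed real $(1,1)$-form $\omega_{\mathcal X}$ on $\mathcal X$. After adding $i\partial\bar\partial$ of a function, we may assume that it restricts to the Ricci-flat metric on each fibre.

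In this section all forms are forms on the fibres, and $\varphi$ is a local potential of $\omega_{\mathcal X}$. We do not normalize $\det\varphi_{i\bar j}$. The formulas for $\partial$ and $b=\bar\partial^*$ in §2.1 remain valid.

### 7.1 Variation of the propagator

Let $s$ be one of the coordinates on $M$. We use the horizontal lift of Siu and Schumacher. This is the global vector field
$$
\xi=\partial_s-\varphi_{s\bar j}D^j,
$$
which is $\omega_{\mathcal X}$-orthogonal to the fibres. It kills $u_j$ and $\bar x^j$, and it commutes with $D^j$.

The Lie derivative along $\xi$ on forms on the fibres is $\mathcal L+\mu$. Here $\mathcal L$ preserves types, and $\mu=\bar\partial\xi$ represents the Kodaira–Spencer class. Decomposing $[\mathcal L+\mu,d]=0$ by type gives
$$
[\mathcal L,\partial]=0,\qquad[\mathcal L,\bar\partial]=[\partial,\mu]. \tag{14}
$$

The operator $\mathcal L$ kills $\partial u_j$ and $d\bar x^j$. We have $\partial u_1\partial u_2\partial u_3=\det(\varphi_{i\bar j})\,\Omega$. Since the volume is constant, this is a constant multiple of $\tilde\Omega=e^K\Omega$. Hence $\mathcal L\tilde\Omega=0$.

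In §§7.1–7.2 we use $\tilde\Omega$ in place of $\Omega$. This multiplies $F_{g,n}$ by $e^{(2-2g)K}$, and so accounts for the term $(2-2g)\partial K$ in $\nabla$. On polyvector fields, $\mathcal L$ is then the derivation that applies $\xi$ to the coefficients in the frame $\theta,d\bar x$. Therefore
$$
[\mathcal L,b]=0,\qquad \partial_s\operatorname{Tr}=\operatorname{Tr}\mathcal L .
$$

Applying (14) to $1$ gives $\partial\mu=0$. Moreover $\mu=-\xi(\varphi_{\bar j\bar k})\,d\bar x^j\theta^k$ has symmetric coefficients. So $\partial\mu=0$ implies $b\mu=0$, and $\mu$ is harmonic.

We have $[\mathcal L,\Delta]=[[\partial,\mu],b]$. As in Lemma 3.1(a), Duhamel's formula gives
$$
[\mathcal L,P_t]=\int_0^tP_{t'}\,\mu\,P_{t-t'}\,dt'. \tag{15}
$$
Also $b\mathcal L\mu_j=0$ and $\bar\partial\mathcal L\mu_j=-\partial(\mu\mu_j)$. By the Hodge decomposition,
$$
\mathcal L\mu_j=(\mathcal L\mu_j)_{\rm harmonic}+\int_0^\infty P_t(\mu\mu_j)\,dt. \tag{16}
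$$

The harmonic term, multiplied by $\tilde\Omega$, is the $(2,1)$-component of $\nabla^{GM}_s[\mu_j\tilde\Omega]$. That component is the Chern connection of the Hodge metric on $H^{2,1}\cong TM\otimes H^{3,0}$. For the Chern connection of $H^{3,0}$, the section $\tilde\Omega$ is parallel in the $(1,0)$ directions. So the harmonic term is the Levi-Civita derivative of $\partial_j$ for the metric $G$.

### 7.2 Proof of (2)

Differentiate the integrand in (1). By (15), differentiating an edge subdivides it and attaches a new leg $\mu$. By (16), differentiating a leg gives the connection term, together with the graph in which the new leg is attached to the old one. Every trivalent graph with $n+1$ legs arises in this way, with the correct automorphism factor.

All these terms are absolutely integrable, locally uniformly on $M$, by Proposition 4.1. Hence $\nabla F_{g,n}=F_{g,n+1}$ as distributions. All iterated $(1,0)$-derivatives of $F_{g,n}$ are therefore continuous. By ellipticity, $F_{g,n}$ is smooth.

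The identity $F_{0,3}=C$ holds by definition.

In genus one there is a single graph. The trace of the diagonal value of a kernel is the supertrace of the operator. So
$$F_{1,1}(\mu)=\frac12\int_0^\infty\operatorname{Str}(\mu P_t)\,dt .$$
Let $N_1$ and $N_2$ be the polyvector degree and the form degree, so that $[N_2,b]=-b$ and $[\partial,N_1]=\partial$. Cyclicity of the supertrace gives
$$
\begin{aligned}
\partial_s\operatorname{Str}(N_1N_2e^{-t\Delta})&=-t\operatorname{Str}\big(N_1N_2[[\partial,\mu],b]e^{-t\Delta}\big)\\
&=t\operatorname{Str}\big(N_1b[\partial,\mu]e^{-t\Delta}\big)=t\operatorname{Str}(\mu P_t).
\end{aligned}
$$
On $(p,q)$-forms, $N_1=3-p$ and $N_2=q$. Also $\sum_p(-1)^p\zeta_{p,q}=0$. So the zeta function associated with the supertrace on the left is $\zeta=\sum(-1)^{p+q}pq\,\zeta_{p,q}$, and
$$
\partial_s\zeta(\lambda)=\frac1{\Gamma(\lambda)}\int_0^\infty t^\lambda\operatorname{Str}(\mu P_t)\,dt .
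$$
By Proposition 4.1, $\operatorname{Str}(\mu P_t)$ is bounded near $t=0$. Differentiating at $\lambda=0$ gives $\partial_s\zeta'(0)=2F_{1,1}(\mu)$. This proves (2).

### 7.3 Proof of (3)

Apply (13) to a coordinate disc in the direction $\partial_i$. Since $h^{1,0}=h^{2,0}=0$, the map $\kappa$ is nonzero only on $H^3$. There it is the adjoint, for the Hodge metric, of multiplication by $\mu_i$.

At a given point normalize $\|\Omega\|=1$ and take the $\mu_j\Omega$ orthonormal. Then the functionals $\beta\mapsto\operatorname{Tr}(\mu_k\beta)$ are orthonormal coordinates on $H^{1,2}$. So for $\beta\Omega\in H^{1,2}$,
$$
\langle\kappa(\beta\Omega),\mu_j\Omega\rangle=\langle\beta\Omega,\mu_i\mu_j\Omega\rangle=\sum_k\operatorname{Tr}(\mu_k\beta)\,\overline{C_{ijk}} .
$$
Hence the kernel of $\kappa$ is
$$
\bar C^{jk}_{\bar i}\,\mu_j\otimes\mu_k+1\otimes\beta_0+\beta_0\otimes1
$$
for some harmonic $\beta_0\in\Omega^{0,2}(\wedge^2T)$.

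The terms containing $1$ contribute nothing to (13). To see this, consider the vertex that carries the leg $1$.

* If it meets two distinct edges, it produces $P_tP_{t'}=0$.
* If it meets an edge and the other leg, it produces $P_t\beta_0=0$.
* If it carries a loop, it produces $\operatorname{Str}P_t$, which vanishes by degree.

Substituting (2) in the remaining term of (13) gives (3). This proves Theorem B. ∎

## 8. Degenerations and the proof of Theorem C

Call a quantity *moderate* if it is $O(|s|^{-N})$ for some $N$. Call two positive quantities, or two metrics, *comparable* if each is bounded by a moderate multiple of the other. We use three known results.

* **Y. Li's uniform $L^\infty$ estimate [YL].** In a polarized algebraic family of Calabi–Yau manifolds over a punctured curve, write the Ricci-flat metrics in the polarization class as $\omega_s=\omega_{FS}+i\partial\bar\partial\phi_s$. Here $\omega_{FS}$ is a Fubini–Study form. Then $\operatorname{osc}\phi_s\le C\,|\log|s||$.
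* **Dodziuk [D].** If $a^{-1}\omega\le\omega'\le a\omega$, then the corresponding positive eigenvalues of the two Hodge Laplacians differ by a factor of at most $a^c$. The exponent $c$ depends only on the dimension.
* **Schmid [S], with the regularity of the Gauss–Manin connection.** Algebraic sections of $\mathcal H$ and of its dual have moderate Hodge norm.

### 8.1 Proof of part 1

After a finite base change, choose a projective semistable model $\mathcal Y$ near $s=0$. Let $\hat\omega$ be the restriction to $X_s$ of a Kähler metric on $\mathcal Y$.

Locally on $\mathcal Y$ we have $s=y_1\cdots y_k$. So $X_s$ is covered by coordinate balls of radius a power of $|s|$, in which $\hat\omega$, its inverse and its derivatives are moderate. By Łojasiewicz's inequality, $\omega_{FS}$ is comparable to $\hat\omega$, and $|\Omega\wedge\bar\Omega|$ is comparable to $\hat\omega^3$.

**Step 1: $\omega_s$ is comparable to $\hat\omega$.** Put $\Box=\operatorname{tr}_{\omega_s}i\partial\bar\partial$ and $e=\operatorname{tr}_{\omega_s}\omega_{FS}$. The Chern–Lu inequality gives $\Box\log e\ge-C_0e$, where $C_0$ depends only on the ambient projective space. Also $\Box\phi_s=3-e$. At a maximum of $\log e-(C_0+1)\phi_s$ we therefore have $e\le3(C_0+1)$. Hence, everywhere,
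$$
e\le3(C_0+1)\exp\big((C_0+1)\operatorname{osc}\phi_s\big),
$$
which is moderate by [YL]. The volume forms of $\omega_s$ and $\omega_{FS}$ are comparable, so the metrics are comparable.

**Step 2: bounded geometry after rescaling.** Let $Z$ be the squared norm of the difference of the connections of $\omega_s$ and $\hat\omega$. Calabi's computation [Y] gives
$$
\Box Z\ge-C_1(Z+1),\qquad \Box\operatorname{tr}_{\hat\omega}\omega_s\ge Z/C_1-C_1 .
$$
The constant $C_1$ is polynomial in the comparison constant of Step 1 and in bounds for the curvature of $\hat\omega$ and its first derivative. The maximum principle applied to $Z+C_1(C_1+1)\operatorname{tr}_{\hat\omega}\omega_s$ shows that $Z$ is moderate.

Multiply $\omega_s$ by a sufficiently large power of $|s|^{-1}$, which does not change $F_{g,n}$. Every point is then the centre of a holomorphic unit coordinate ball in which the metric is $C^1$-close to the Euclidean one. Elliptic estimates for the Ricci-flat equation bound all derivatives of the metric on smaller balls, uniformly in $s$. The volume remains moderate. Rescale $\Omega$ so that $\det\varphi_{i\bar j}=1$; this changes $F_{g,n}$ by a factor comparable to $1$.

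**Step 3: the spectral gap.** The field $s\partial_s$ lifts locally to $y_1\partial_{y_1}$, and hence, by a partition of unity, to a smooth $(1,0)$ vector field on $\mathcal Y$. Flow along its real and imaginary parts for time $O(|\log|s||)$. By Gronwall's inequality, this gives diffeomorphisms from a fixed fibre to $X_s$ with moderate bi-Lipschitz constants. By Step 1 and [D], $1/\lambda_1$ is moderate, where $\lambda_1$ is the least positive eigenvalue of $\Delta$.

**Step 4: the estimate.** On a single fibre, the constants in Propositions 3.2 and 4.1 depend only on finitely many derivatives of the metric in the charts, apart from a power of the volume that comes from integrating the roots. For the remainder in the heat expansion, this follows from Duhamel's formula, the bound $\|e^{-t\Delta}\|_{L^2}\le1$ and local elliptic estimates.

The same elliptic estimates give $\|P_t\|_{C^N}\le Ce^{-\lambda_1(t-1)}$ for $t\ge1$. They also give $\|\mu\|_{C^N}\le C\|\mu\|_{L^2}$ for harmonic $\mu$. Hence
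$$
|F_{g,n}(\mu_1,\dots,\mu_n)|\le C\,(1+\operatorname{Vol})^{C}(1+\lambda_1^{-1})^{C}\prod_i\|\mu_i\|_{L^2},
$$
with $C$ independent of $s$. The norm $\|\mu\|_{L^2}$ is a constant multiple of $\operatorname{Vol}^{1/2}\|\mu\|$. This proves part 1. ∎

### 8.2 Proof of part 2

Let $\mathcal W$ be the given Lagrangian complement of $\mathrm{Fil}^2$. The intersection form identifies $\mathcal W$ with the dual of $\mathrm{Fil}^2$. The conjugate $\overline{\mathrm{Fil}^2}$ is another Lagrangian complement. So it is the graph of a map $\mathcal W\to\mathrm{Fil}^2$, which is a symmetric tensor $\Sigma\in\mathrm{Fil}^2\otimes\mathrm{Fil}^2$.

Put $\chi_j=[\mu_j\Omega]$, so that $\nabla^{GM}_{\bar i}\chi_j=G_{j\bar i}\Omega$. The derivative of the subspace $\overline{\mathrm{Fil}^2}$ in the direction $\partial_{\bar i}$ is $\kappa:H^{1,2}\to H^{2,1}$. With the appropriate sign in the identification above, §7.3 gives $\partial_{\bar i}\Sigma=\bar C^{jk}_{\bar i}\chi_j\otimes\chi_k$. Write
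$$
\Sigma=S^{jk}\chi_j\otimes\chi_k-S^j(\chi_j\otimes\Omega+\Omega\otimes\chi_j)+2S\,\Omega\otimes\Omega .
$$
Comparing coefficients gives (4). These are the propagators in the statement.

The subspace $\overline{\mathrm{Fil}^2}$ is the Hodge-orthogonal complement of $\mathrm{Fil}^2$. So, up to sign, $\Sigma$ is the orthogonal projection of $\mathcal W$ to $\mathrm{Fil}^2$. By [S], the propagators have moderate Weil–Petersson norm along every algebraic curve. By part 1, both $F_g$ and $\mathcal G_g$ are moderate along every algebraic curve. Hence so is the holomorphic function $f_g=F_g-\mathcal G_g$.

Choose a smooth compactification of $M$ whose boundary is a divisor. Near a general point of a boundary component, take algebraic local coordinates $(s,a)$ in which that component is $s=0$. Write $f_g=\sum_{k\in\mathbb Z}c_k(a)s^k$. For each $a$, only finitely many $c_k(a)$ with $k<0$ are nonzero. By Baire's theorem, only finitely many of the holomorphic functions $c_k$ with $k<0$ are nonzero.

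So $f_g$ has at most a pole along each boundary component. By Hartogs' theorem it is meromorphic on the compactification, and hence rational. It has no poles on $M$, so it is regular there. ∎

## References

[BCOV] M. Bershadsky, S. Cecotti, H. Ooguri, C. Vafa, *Kodaira–Spencer theory of gravity and exact results for quantum string amplitudes*, Comm. Math. Phys. 165 (1994), 311–427.

[BGV] N. Berline, E. Getzler, M. Vergne, *Heat Kernels and Dirac Operators*, Springer, 1992.

[CH] A. Conca, J. Herzog, *Castelnuovo–Mumford regularity of products of ideals*, Collect. Math. 54 (2003), 137–152.

[CL1] K. Costello, S. Li, *Quantum BCOV theory on Calabi–Yau manifolds and the higher genus B-model*, arXiv:1201.4501.

[CL2] K. Costello, S. Li, *Quantization of open-closed BCOV theory, I*, arXiv:1505.06703.

[D] J. Dodziuk, *Eigenvalues of the Laplacian on forms*, Proc. Amer. Math. Soc. 85 (1982), 437–443.

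[FLY] H. Fang, Z. Lu, K.-I. Yoshikawa, *Analytic torsion for Calabi–Yau threefolds*, J. Differential Geom. 80 (2008), 175–259.

[Ka] M. Kapranov, *Rozansky–Witten invariants via Atiyah classes*, Compositio Math. 115 (1999), 71–113.

[Li] S. Li, *BCOV theory on the elliptic curve and higher genus mirror symmetry*, arXiv:1112.4063.

[LW] S. Li, M. Wang, *On the exact quantization of BCOV theory on Calabi–Yau manifolds*, arXiv:2610.21927.

[S] W. Schmid, *Variation of Hodge structure: the singularities of the period mapping*, Invent. Math. 22 (1973), 211–319.

[ST] Y. Shen, J. Tu, *B-model categorical enumerative invariants and holomorphic anomaly equations*, arXiv:2606.07960.

[W] M. Wang, *Feynman graph integrals on $\mathbb C^d$*, Comm. Math. Phys. 406 (2025), article 116.

[WY1] M. Wang, J. Yan, *Feynman graph integrals on Kähler manifolds*, arXiv:2507.09170.

[WY2] M. Wang, J. Yan, *Renormalizations in holomorphic field theories on Kähler manifolds*, arXiv:2608.00546.

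[Y] S.-T. Yau, *On the Ricci curvature of a compact Kähler manifold and the complex Monge–Ampère equation, I*, Comm. Pure Appl. Math. 31 (1978), 339–411.

[YL] Y. Li, *Uniform Skoda integrability and Calabi–Yau degeneration*, Anal. PDE 17 (2024).
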